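# BERNSTEIN–SATO IDEALS AND THE BRUHAT GRAPH

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the Bernstein–Sato ideals of the Schubert divisors at every point of the flag variety of a symmetrizable Kac–Moody algebra. The ideals are principal, and their generators are explicit products of linear forms indexed by edges of the Bruhat graph. The same holds for the boundary of any Schubert variety of finite codimension. For the deepest point of a finite dimensional flag variety this is a theorem of Kashiwara. As consequences we obtain Budur's linearity conjecture and Igusa's strong monodromy conjecture for the tuple of principal minors on any Bruhat cell.

**Table of Contents**

1. Delta functions on Schubert cells
2. The universal module and its hyperbolic fibres
3. Primes of height one
4. Proof of the Flatness theorem
5. Applications to $b$-functions and zeta functions

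## 0. Introduction

Let $\mathfrak g$ be a symmetrizable Kac–Moody algebra, with Weyl group $W$ and fundamental weights $\omega_i$. For $w\in W$, the Bruhat cell $X_w$ is an affine space of dimension $\ell(w)$. It carries the generalized principal minors
$$f_i(n)=\langle v_{\omega_i}^*,\,n\dot w\,v_{\omega_i}\rangle,\qquad n\in N^+\cap wN^-w^{-1}\simeq X_w .$$
These polynomials are local equations of the Schubert divisors at the point $w$ of the flag variety. The nonconstant ones are also the frozen cluster variables of the cell, cf. [GLS].

Write $f^\lambda=\prod f_i^{\lambda_i}$, where the $\lambda_i=\langle\lambda,\alpha_i^\vee\rangle$ are variables. For a dominant integral weight $\mu$, the *Bernstein–Sato ideal* is
$$B_w^\mu=\{\,b\in\mathbb C[\lambda]\ \mid\ b(\lambda)f^\lambda\in \mathcal D(X_w)[\lambda]\,f^{\lambda+\mu}\,\}.$$

Such ideals are defined for any tuple of polynomials. They are nonzero [Sa], they need not be principal [BM], and their zero loci are known up to integer translations [BVWZ]. Budur [Bu] conjectured that they are generated by products of linear forms. Exact computations are scarce.

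The closest earlier result is due to Kashiwara [K1], who found the $b$-function when $\mathfrak g$ is finite dimensional and $w$ is the longest element. Gyoja [Gy] studied its parabolic analogue. Both work globally, with the enveloping algebra. This gives only an upper bound at other points $w$, and an infinite Weyl group has no longest element. To our knowledge the local problem has remained open, even in finite type. We solve it in general.

**Theorem 0.1.** *For every $w\in W$ and every dominant integral $\mu$, the ideal $B_w^\mu$ is principal, with generator*
$$\prod_{\beta>0,\ s_\beta\le w}\ \ \prod_{j=0}^{\langle\mu,\beta^\vee\rangle-1}\bigl(\langle\lambda+\rho,\beta^\vee\rangle+j\bigr).$$
*Here $\beta$ runs over real roots, and $\le$ is the Bruhat order.*

For example, in rank two with $\langle\alpha_0,\alpha_1^\vee\rangle=-k<0$ and $w=s_0s_1s_0$, one has $f_0=xz-y^k$ and $f_1=y$. The case $\mu=\omega_1$ corresponds to the identity
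$$\bigl(k^2y^{k-1}\partial_x\partial_z-y\partial_y^2+(k\lambda_0+2\lambda_1+k+1)\partial_y\bigr)f^{\lambda+\omega_1}=(\lambda_1+1)(k\lambda_0+\lambda_1+k+1)\,f^\lambda .$$
For $w=3412\in S_4$ the tuple is $(a,\,ad-bc,\,-d)$, and five roots occur on a cell of dimension four. Imaginary roots never occur, in contrast with the Shapovalov determinant.

The theorem confirms Budur's conjecture for these tuples. In §5 we deduce the strong monodromy conjecture for them, and find the roots of the ordinary Bernstein–Sato polynomial of $f^\mu$ when every nonconstant $f_i$ divides $f^\mu$. We do not determine the multiplicities of these roots. We make no claim about either conjecture for general polynomials.

The main point is that $\mathcal D[\lambda]f^\lambda$ is flat over $\mathbb C[\lambda]$. This reduces the problem to generic points of hyperplanes, a strategy familiar from [AJS] and [F]. At regular parameters the module is a direct summand of a module defined by a regular sequence. At singular parameters we compare it with a translate at a regular parameter. The comparison uses algebraic versions of the hyperbolic localization functors of [Br], with a different cocharacter at each fixed point. The two extreme lattices in §3 are those of the $b$-function lemma of Beilinson and Bernstein [BB].

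In §1 we fix the setting and state a more general form of Theorem 0.1. Section 2 introduces the universal module. Section 3 treats codimension one, and §4 proves flatness. The main theorem and its corollaries are deduced in §5.

## 1. Delta functions on Schubert cells

Let $\mathfrak h$ be the Cartan subalgebra, with linearly independent simple roots and simple coroots. Let $Q\subset P\subset\mathfrak h^*$ be the root lattice and a weight lattice containing the $\omega_i$. Let $T$ be the torus with character lattice $P$. Put $\rho=\sum\omega_i$, and fix a real $\rho^\vee\in\mathfrak h$ with $\langle\alpha_i,\rho^\vee\rangle=1$ for all $i$. We write
$$R=\mathbb C[\mathfrak h^*],\qquad \mathbb K=\operatorname{Frac}R,\qquad \nu=\lambda+\rho,$$
where $\lambda$ is the variable point of $\mathfrak h^*$. The set $\operatorname{Inv}(u)=\{\alpha>0\mid u^{-1}\alpha<0\}$ consists of real roots, and its sum is $\rho-u\rho$.

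**Lemma 1.1.** *If $x\in W$ and $x-1$ has rank one on $\mathfrak h^*$, then $x$ is a reflection. A reflection is determined by its fixed hyperplane.*

*Proof.* If $\det x=1$, then $(x-1)^2=0$, so $x\rho+x^{-1}\rho=2\rho$. This is impossible, since both $\rho-x^{\pm1}\rho$ are nonempty sums of positive roots. This also proves the second assertion.

So $x$ is an involution. The points $\mu+x\mu$, with $\mu$ real and strictly dominant, lie in the Tits cone and fill an open subset of the real fixed hyperplane. Their stabilizers are generated by reflections [Kac, 3.12]. As $W$ is countable, some reflection $s$ fixes the whole hyperplane. Then $xs=1$ by the first paragraph. $\square$

Fix $w\in W$. From now on $u$ and $v$ denote elements $\le w$.

We use the standard finite dimensional model of Kashiwara's flag scheme $G/B$, see [K2], [K3], [Ku]. The union of the orbits $N^-uB/B$, $u\le w$, is open. Divide it by the subgroup of $N^-$ corresponding to all roots of sufficiently large height. The quotient $Y$ has the following properties.

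**(a)** $Y$ is a smooth variety defined over $\mathbb Q$. A group $T\ltimes N$ acts on it, where $N$ is a unipotent quotient of $N^-$ with $\dim N=\dim Y$. The $N$-orbits are the cells $Y^u$, $u\le w$.

**(b)** For dominant $\mu\in P$, the function $g\mapsto\langle v_\mu^*,\dot u^{-1}gv_\mu\rangle$ defines a section $\Delta_{u,\mu}$ of a line bundle $L_\mu$ on $Y$. It is multiplicative in $\mu$, so it makes sense as a rational section for all $\mu\in P$. All these sections are invertible on the chart $Y_u=\{\Delta_{u,\rho}\ne0\}$. The chart $Y_u$ meets $Y^v$ if and only if $v\le u$.

**(c)** Let $N_u\subset N$ be the image of $N^-\cap uN^-u^{-1}$. The action gives an isomorphism $N_u\times X_u\simeq Y_u$, taking $N_u\times\{u\}$ onto $Y^u$. The group $N_u$ fixes $\Delta_{u,\mu}$, and $N$ fixes the restriction of $\Delta_{u,\mu}$ to $Y^u$.

We say that $\varphi$ has weight $\gamma$ if $\varphi(tg)=t^\gamma\varphi(g)$ for $t\in T$. Thus $\Delta_{u,\mu}$ has weight $u\mu$. Let $\Psi$ be the multiset of positive roots whose negatives are the roots of $\mathfrak n=\operatorname{Lie}N$. By (c), $Y_u$ is an affine space with coordinates $y_\alpha$, $\alpha\in\Psi$, of two kinds:

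- *normal* coordinates on $X_u$, with $\alpha\in\operatorname{Inv}(u)$ and $\operatorname{wt}y_\alpha=\alpha$;
- *tangent* coordinates on $N_u$, with $\alpha\notin\operatorname{Inv}(u)$ and $\operatorname{wt}y_\alpha=-\alpha$.

Let $\widetilde{\mathcal D}$ be the universal sheaf of twisted differential operators attached to the bundles $L_\mu$, as in [BB] or [BG, §2]. Its restriction to $Y_u$ is $\mathcal D_{Y_u}\otimes R$, acting on $(\mathcal O_{Y_u}\otimes R)\Delta_u^\lambda$. Differentiating left translation by $x\in\mathfrak h\oplus\mathfrak n$ gives a global operator $\theta_x$. If $x\in\mathfrak n$ has root $-\alpha$, then $\theta_x$ has weight $\alpha$. For $h\in\mathfrak h$ we have, on $Y_u$,
$$\theta_h=\sum_\alpha\langle\operatorname{wt}y_\alpha,h\rangle\,y_\alpha\partial_\alpha+\langle u\lambda,h\rangle. \tag{1.2}$$

On the chart $Y_v$, let $\delta_v$ be the delta function in the normal coordinates, and put $\delta_v^\lambda=\delta_v\Delta_v^\lambda$. It generates the module $\mathcal H^{\ell(v)}_{Y^v}(\mathcal O_{Y_v})\otimes R$. Let $\mathcal M_v$ be the direct image of this module under the affine open embedding $Y_v\subset Y$, and set
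$$\mathcal N_v=\widetilde{\mathcal D}\,\delta_v^\lambda\subset\mathcal M_v .$$
These modules vanish on $Y_u$ unless $v\le u$. We have
$$\theta_x\delta_v^\lambda=0\quad(x\in\mathfrak n),\qquad \theta_h\delta_v^\lambda=\langle v\nu-\rho,h\rangle\,\delta_v^\lambda\quad(h\in\mathfrak h). \tag{1.3}$$
The second formula follows from (1.2). For the first, the vector field of $x$ is tangent to $Y^v$, so $\theta_x$ multiplies $\delta_v^\lambda$ by a function on $Y^v$. For a root vector $x$ this function has positive weight, hence is zero.

For $\kappa\in P$, let $\mathcal N_v^\kappa\subset\mathcal M_v$ be the submodule generated on each $Y_u$ by $(\Delta_{v,\kappa}/\Delta_{u,\kappa})\delta_v^\lambda$. The substitution $\lambda\mapsto\lambda+\kappa$ is a $\mathcal D_{Y_u}$-linear automorphism of $\mathcal M_v|_{Y_u}$ taking $\mathcal N_v$ to $\mathcal N_v^\kappa$. So, chart by chart, $\mathcal N_v^\kappa$ near $\nu_0$ has the properties of $\mathcal N_v$ near $\nu_0+\kappa$. We call this *translation*. Note that $\mathcal N_v^\mu\subset\mathcal N_v$ for dominant $\mu$, and that $\mathcal M_v=\bigcup_k\mathcal N_v^{-k\rho}$.

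Let $E(v,w)$ be the set of positive real roots $\beta$ with $v<vs_\beta\le w$. These label the edges at $v$ in the Bruhat graph of the interval $[v,w]$.

**Flatness theorem 1.4.** *The module $\mathcal N_v$ is flat over $R$.*

**Theorem 1.5.** *For dominant $\mu\in P$, the annihilator in $R$ of $\Gamma(Y_w,\mathcal N_v/\mathcal N_v^\mu)$ is generated by*
$$b_{v,w}^\mu=\prod_{\beta\in E(v,w)}\ \prod_{j=0}^{\langle\mu,\beta^\vee\rangle-1}\bigl(\langle\nu,\beta^\vee\rangle+j\bigr).$$

For $v=e$, the function $\Delta_{e,\omega_i}/\Delta_{w,\omega_i}$ on $Y_w=N_w\times X_w$ is the pullback of $f_i$. So Theorem 0.1 is the case $v=e$.

## 2. The universal module and its hyperbolic fibres

**Definition.** The universal module is $\mathcal P=\widetilde{\mathcal D}/\widetilde{\mathcal D}\,\theta(\mathfrak n)$.

Let $A=\mathbb C[\mathfrak h^*\times\mathfrak h^*]$, with coordinates $(\eta,\nu)$. We let $\langle\eta,h\rangle$ act on $\mathcal P$ as right multiplication by $\theta_h+\langle\rho,h\rangle$. Thus $A$ acts by $\widetilde{\mathcal D}$-endomorphisms. Let $I_v\subset A$ be the ideal of the graph $\eta=v\nu$, and let $A$ act on $\mathcal M_v$ through $A/I_v=R$. By (1.3) there is an $A$-linear surjection
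$$p_v:\mathcal P\to\mathcal N_v,\qquad 1\mapsto\delta_v^\lambda .$$

**Lemma 2.1.** *The Chevalley–Eilenberg complex $\widetilde{\mathcal D}\otimes\Lambda^\bullet\mathfrak n$ is a resolution of $\mathcal P$, and $\mathcal P$ is flat over $R$.*

*Proof.* Filter by order, with $R$ in degree zero. The associated graded complex is the Koszul complex of the moment map $T^*Y\to\mathfrak n^*$, tensored with $R$. The zero fibre of this map is a finite union of conormal bundles. Its codimension is $\dim Y=\dim\mathfrak n$, so the Koszul complex is a resolution. Hence so is the original complex, and $\operatorname{gr}\mathcal P$ is free over $R$ on each chart. $\square$

Let $\mathcal C$ be the category of quasi-coherent $\widetilde{\mathcal D}$-modules $M$ such that, on each chart $Y_u$, the tangent derivatives $\partial_\alpha$ act locally nilpotently. Equivalently,
$$\Gamma(Y_u,M)=\mathcal O(N_u)\otimes M(u)$$
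for a module $M(u)$ over $\mathcal D(X_u)\otimes R$. This category is closed under subquotients, extensions and direct limits. It contains $\mathcal P$, by (c). By translation it contains all the $\mathcal N_v^\kappa$, and hence $\mathcal M_v$.

For an $R$-module $q$, write $\delta_u[q]$ for the module $\mathcal H^{\ell(u)}_{Y^u}(\mathcal O_{Y_u})\otimes_{\mathbb C}q$ on $Y_u$.

**Lemma 2.2.** *If $M\in\mathcal C$ vanishes on $Y_{u'}$ for all $u'<u$, then $M|_{Y_u}=\delta_u[q]$ for some $q$.*

*Proof.* By (b), $M|_{Y_u}$ is supported on $Y^u$. Apply Kashiwara's lemma to $M(u)$. $\square$

Let $\xi\in\mathfrak h$ be real and nonzero on all of $\Psi$. Call a coordinate $y_\alpha$ of $Y_u$ *positive* or *negative* according to the sign of $\langle\operatorname{wt}y_\alpha,\xi\rangle$. With $D=\mathcal D(Y_u)$, put
$$E_\xi=D\Big/\Bigl(\sum_{\text{positive}}y_\alpha D+\sum_{\text{negative}}\partial_\alpha D\Bigr),\qquad \sigma_u^\xi(M)=E_\xi\overset{L}{\otimes}_D\Gamma(Y_u,M)\,[-d].$$
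Here $d$ is the number of positive normal coordinates plus the number of negative tangent ones. The functor $\sigma_u^\xi$ commutes with localization. The shift is chosen so that
$$\sigma_u^\xi(\delta_u[q])=q\quad\text{in degree }0,\text{ for every }\xi. \tag{2.3}$$

Two special cases will be used. For $M\in\mathcal C$:

- $\sigma_u^!(M):=\sigma_u^{\rho^\vee}(M)$ is the Koszul complex of the normal coordinates on $M(u)$, in degrees $\ge0$.
- $\sigma_u^*(M):=\sigma_u^{-\rho^\vee}(M)$ is the de Rham complex of $M(u)$, in degrees $\le0$.

For $u\ne v$, the function $\Delta_{v,\rho}/\Delta_{u,\rho}$ vanishes at the point $u$ and is invertible on $\mathcal M_v$. So the derived fibre of $\mathcal M_v$ at $u$ is zero, that is,
$$\sigma_u^!(\mathcal M_v)=0\qquad(u\ne v). \tag{2.4}$$

**Proposition 2.5.** *The object $\sigma_u^\xi(\mathcal P)$ is represented by a direct sum of complexes of $A$-modules $C_\gamma$, $\gamma\in Q$, such that:*

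*(i) $\eta=u\nu+\gamma$ on $C_\gamma$;*

*(ii) for $\gamma\ne0$, we have $C_\gamma=0$ unless $\langle\gamma,\xi\rangle>0$;*

*(iii) $C_0=R$, in degree $0$.*

*Proof.* By Lemma 2.1 we may use the complex $E_\xi\otimes R\otimes\Lambda^\bullet\mathfrak n$. A basis of $\Lambda^\bullet\mathfrak n$ is indexed by exponents $\varepsilon_\alpha\in\{0,1\}$. On the corresponding summand, $\langle\eta,h\rangle$ acts as right multiplication by $\theta_h+\langle\rho-\sum\varepsilon_\alpha\alpha,h\rangle$. This action commutes with the differential.

The module $E_\xi$ has a monomial basis indexed by integers $n_\alpha$, the eigenvalues of right multiplication by $y_\alpha\partial_\alpha$. Here $n_\alpha\ge0$ for positive coordinates, and $n_\alpha\le-1$ for negative ones.

Use (1.2) and the equality $u\lambda+\rho=u\nu+\sum_{\operatorname{Inv}(u)}\alpha$. On a basis vector we get
$$\eta-u\nu=\sum_\alpha k_\alpha\operatorname{wt}y_\alpha,\qquad k_\alpha=\begin{cases}n_\alpha+1-\varepsilon_\alpha&\text{if }y_\alpha\text{ is normal},\\ n_\alpha+\varepsilon_\alpha&\text{if }y_\alpha\text{ is tangent}.\end{cases}$$
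So $k_\alpha\ge0$ for positive coordinates and $k_\alpha\le0$ for negative ones. The pairing with $\xi$ is therefore positive, unless all $k_\alpha$ vanish. That happens for exactly one basis vector, and it has $\sum\varepsilon_\alpha=d$. $\square$

**Corollary 2.6.** *The maps $p_v$ give an embedding $\mathcal P\subset\bigoplus_v\mathcal N_v$ and an isomorphism $\mathcal P\otimes_R\mathbb K\simeq\bigoplus_v\mathcal M_v\otimes_R\mathbb K$.*

*Proof.* Let $\mathfrak q\subset A$ be a prime with $\mathcal P_{\mathfrak q}\ne0$. Take $u$ minimal such that $\mathcal P_{\mathfrak q}$ is nonzero on $Y_u$. By Lemma 2.2 and (2.3), both $\sigma_u^!(\mathcal P_{\mathfrak q})$ and $\sigma_u^*(\mathcal P_{\mathfrak q})$ are nonzero. Proposition 2.5 then forces $\mathfrak q\supset I_u$. Hence $\mathcal P\otimes_R\mathbb K$ is the direct sum of the localizations $\mathcal P_{I_v}$.

By Proposition 2.5, $\sigma_u^!(\mathcal P_{I_v})$ is zero for $u\ne v$ and is $\mathbb K$ for $u=v$. By Lemma 2.2, $\mathcal P_{I_v}$ vanishes on $Y_u$ for $u<v$, and equals $\delta_v[\mathbb K]$ on $Y_v$. So $p_v:\mathcal P_{I_v}\to\mathcal M_v\otimes\mathbb K$ is an isomorphism on $Y_v$.

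With (2.4), it follows that every $\sigma_u^!$ kills the cone of this map. Apply Lemma 2.2 at a minimal chart on which the kernel or the cokernel is nonzero. We find that both are zero. The embedding follows because $\mathcal P$ is torsion-free over $R$. $\square$

In particular, suppose that a prime $\mathfrak q\subset A$ contains $I_v$ for just one $v$, and put $\mathfrak p=\mathfrak q\cap R$. Then
$$\mathcal P_{\mathfrak q}=\mathcal N_{v,\mathfrak p},\quad\text{and this module is flat over }R. \tag{2.7}$$

## 3. Primes of height one

Throughout this section we fix $v$ and a prime $\mathfrak p=(t)\subset R$ of height one.

Call $u\ne v$ a *neighbour* of $v$ if $v\nu-u\nu$ is congruent modulo $\mathfrak p$ to some $\gamma\in Q$. By Lemma 1.1 there is at most one neighbour. If there is one, then
$$u=vs_\beta,\qquad \mathfrak p=(\langle\nu,\beta^\vee\rangle-m),\qquad \gamma=m\,v\beta \tag{3.1}$$
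for a positive real root $\beta$. We have $m\in\mathbb Z$, since real roots are primitive in $Q$. The neighbour is *upper* if $u>v$. This means that $v\beta>0$, or equivalently that $\beta\in E(v,w)$.

A *lattice* is a submodule of $\mathcal M_{v,\mathfrak p}$ which agrees with it on $Y_v$. Since $\mathcal M_v$ is a direct image from $Y_v$, every nonzero submodule of $\mathcal M_{v,\mathfrak p}$ is a power of $t$ times a lattice. Submodules are understood to be stable under $R_{\mathfrak p}$.

**Lemma 3.2.** *Let $M$ be a nonzero subquotient of $\mathcal M_{v,\mathfrak p}$ vanishing on $Y_v$. Then $v$ has an upper neighbour $u$, we have $M|_{Y_u}=\delta_u[q]$ with $q\ne0$, and $tM=0$.*

*Proof.* Take $u$ minimal with $M|_{Y_u}\ne0$. Then $u>v$ and $M|_{Y_u}=\delta_u[q]$.

By (1.3) and translation, the operators $\theta_h-\langle v\lambda,h\rangle$ act diagonalizably on $\Gamma(Y_u,\mathcal M_v)$, with weights in $Q$. The same then holds for $M$. On the subspace $\delta_u\otimes q$, the operator $\theta_h$ acts by $\langle u\nu-\rho,h\rangle$. So $q$ is a direct sum of modules on which $v\nu-u\nu$ equals an element of $Q$. Hence $u$ is the neighbour of $v$, and $tq=0$.

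Finally, $tM$ vanishes on both $Y_v$ and $Y_u$. By what was just proved, it is zero. $\square$

So if $v$ has no upper neighbour, $\mathcal M_{v,\mathfrak p}$ is the only lattice. For the rest of this section, let $u$ be an upper neighbour, with $\beta$ and $m$ as in (3.1).

For a lattice $L$, write $(\mathcal M_{v,\mathfrak p}/L)|_{Y_u}=\delta_u[q]$. By (2.3) and (2.4),
$$\sigma_u^!(L)=q[-1]. \tag{3.3}$$
Thus $L=\mathcal M_{v,\mathfrak p}$ if and only if $H^1\sigma_u^!(L)=0$.

If instead $\sigma_u^*(L)=0$, then $L$ is the *smallest lattice*. Indeed, for another lattice $L'$, the quotient $L/(L\cap L')$ has the form $\delta_u[q']$ on $Y_u$. Since $H^0\sigma_u^*$ is right exact, $q'=0$. So $L\subset L'$ by Lemma 3.2.

**Proposition 3.4.** *Put $\mathfrak q=I_v+\mathfrak pA$.*

*(i) If $m\le0$, then $\mathcal N_{v,\mathfrak p}=\mathcal M_{v,\mathfrak p}$.*

*(ii) If $m>0$, then $\sigma_u^*(\mathcal N_{v,\mathfrak p})=0$, so $\mathcal N_{v,\mathfrak p}$ is the smallest lattice.*

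*(iii) If $m=0$, then $p_v$ maps the kernel of $p_u:\mathcal P_{\mathfrak q}\to\mathcal N_{u,\mathfrak p}$ isomorphically onto a power of $t$ times the smallest lattice.*

*Proof.* If $m\ne0$, then $\mathcal P_{\mathfrak q}=\mathcal N_{v,\mathfrak p}$ by (2.7). Apply Proposition 2.5 with $\gamma=m\,v\beta$. This module is killed by $\sigma_u^!$ if $m<0$, and by $\sigma_u^*$ if $m>0$.

Let $m=0$. Then $\mathcal P_{\mathfrak q}\subset\mathcal N_{v,\mathfrak p}\oplus\mathcal N_{u,\mathfrak p}$, and $\sigma_u^\xi(\mathcal P_{\mathfrak q})=R_{\mathfrak p}$ for all $\xi$. The kernel of $p_v$ lies in $\mathcal N_{u,\mathfrak p}$, so it has the form $\delta_u[q]$ on $Y_u$. The long exact sequence gives $H^1\sigma_u^!(\mathcal N_{v,\mathfrak p})=0$, which completes (i).

The map $\sigma_u^*(p_u):R_{\mathfrak p}\to R_{\mathfrak p}$ is surjective by right exactness, hence bijective. So $\sigma_u^*$ kills the kernel of $p_u$, which proves (iii). $\square$

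It remains to see that the two extreme lattices differ.

**Proposition 3.5.** *We have $\sigma_u^*(\mathcal M_{v,\mathfrak p})\ne0$.*

*Proof.* We have $Y^v\cap Y_u=N_u\times Z$, where $Z=Y^v\cap X_u$ is smooth and affine. The functions $g_\mu=\Delta_{v,\mu}/\Delta_{u,\mu}$ are invertible on $Z$. Up to a shift, $\sigma_u^*(\mathcal M_v)$ is the de Rham complex of $(\mathcal O(Z)\otimes R)g^\lambda$. This is a bounded complex of free $R$-modules of countable rank.

Suppose it is acyclic at $\mathfrak p$. Then it is acyclic after inverting countably many elements outside $\mathfrak p$. Hence its fibre at some closed point $\lambda_0$ of the hyperplane is acyclic. By Deligne's comparison theorem [De], $H^\bullet(Z,\mathcal L)=0$, where $\mathcal L$ is the rank one local system defined by $g^{\lambda_0}$.

Put $\alpha=v\beta\in\operatorname{Inv}(u)$. Let $T'$ be the maximal compact subgroup of $(\ker\alpha)^\circ\subset T$. The function $g_\mu$ has weight $\langle\mu,\beta^\vee\rangle\alpha$, so it is $T'$-invariant, and $\mathcal L$ is $T'$-equivariant. Thus $H^\bullet_{T'}(Z,\mathcal L)=0$. The localization theorem in equivariant cohomology gives $H^\bullet(Z^{T'},\mathcal L)=0$.

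The roots in $\operatorname{Inv}(u)$ are pairwise non-proportional, so $X_u^{T'}$ is the $y_\alpha$-axis. This axis lies on the $T$-stable projective line joining $u$ to $v=s_\alpha u$, and its nonzero points lie in $Y^v$. So $Z^{T'}=\mathbb C^\times$. There $g^{\lambda_0}$ is a multiple of $y_\alpha^{\langle\lambda_0,\beta^\vee\rangle}$, and the exponent is an integer. So $\mathcal L$ is trivial on $\mathbb C^\times$, a contradiction. $\square$

## 4. Proof of the Flatness theorem

Fix $v_0\le w$ and a closed point $\nu=\nu_0$, with maximal ideal $\mathfrak m\subset R$. We show that $\mathcal N_{v_0,\mathfrak m}$ is flat. Put
$$\mathfrak q=I_{v_0}+\mathfrak mA,\qquad S=\{v\le w\mid v\nu_0=v_0\nu_0\},\qquad \zeta=-v_0^{-1}\rho .$$

**A filtration.** Order $S$ by increasing $\langle v\zeta,\rho^\vee\rangle$, breaking ties arbitrarily. Then $v_0$ comes first.

By Corollary 2.6, $\mathcal P_{\mathfrak q}\subset\bigoplus_{v\in S}\mathcal N_{v,\mathfrak m}$. Let $F^v\subset\mathcal P_{\mathfrak q}$ consist of the sections whose components before $v$ vanish. The successive quotients of this filtration are the nonzero modules
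$$\mathcal G_v=p_v(F^v)\subset\mathcal M_{v,\mathfrak m},\qquad\text{with}\quad \mathcal G_{v_0}=\mathcal N_{v_0,\mathfrak m}.$$
On $Y_v$ we have $\mathcal G_v=\delta_v[\mathfrak a_v]$ for a nonzero ideal $\mathfrak a_v\subset R_{\mathfrak m}$. Divide the embedding of $\mathcal G_v$ by the greatest common divisor of $\mathfrak a_v$. We may then assume that $\mathfrak a_v$ lies in no prime of height one.

**A regular parameter.** For each $u$ choose a real $\xi_u$, nonzero on $\Psi$, as follows.

- If $u\in S$, take $\xi_u=-uv_0^{-1}\rho^\vee$.
- If $\gamma_u:=v_0\nu_0-u\nu_0$ is a nonzero element of $Q$, require $\langle\gamma_u,\xi_u\rangle<0$.
- Otherwise make any choice.

Write $\sigma_u=\sigma_u^{\xi_u}$. By Proposition 2.5,
$$\sigma_u(\mathcal P_{\mathfrak q})=R_{\mathfrak m}\ \text{ if }u\in S,\qquad \sigma_u(\mathcal P_{\mathfrak q})=0\ \text{ if }u\notin S. \tag{4.1}$$

Apply a $\mathbb Q$-linear projection $\mathbb C\to\mathbb Q$ to the coordinates of $\nu_0$ in a basis of $P$. This gives a rational weight $\nu_1$. Any rational linear form that takes a rational value at $\nu_0$ takes the same value at $\nu_1$. For a large and sufficiently divisible integer $n$, put
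$$\kappa=n\nu_1+\zeta\in P,\qquad \mathcal V_v=\mathcal N_{v,\mathfrak m}^\kappa\quad(v\in S).$$

**Lemma 4.2.** *Each $\mathcal V_v$ is flat over $R$, and $\sigma_u(\mathcal V_v)=0$ for all $u\ne v$.*

*Proof.* For $u\ne v$ put $\gamma'=v(\nu_0+\kappa)-u(\nu_0+\kappa)$. We claim that either $\gamma'\notin Q$ or $\langle\gamma',\xi_u\rangle<0$.

If $\gamma_u\notin Q$, then $\gamma'\notin Q$, because $v\kappa-u\kappa\in Q$. If $\gamma_u\in Q$, then
$$\gamma'=(n+1)\gamma_u+v\zeta-u\zeta .$$
For $\gamma_u\ne0$ the claim holds because $n$ is large. For $\gamma_u=0$ we have $u\in S$, and
$$\langle\gamma',\xi_u\rangle=\langle x\rho-\rho,\rho^\vee\rangle<0,\qquad x=v_0u^{-1}vv_0^{-1}\ne1 .$$

In particular $\gamma'\ne0$. So (2.7) applies to $\mathcal N_v$ at the point $\nu_0+\kappa$. Both assertions now follow from (2.7) and Proposition 2.5 by translation. $\square$

**Lemma 4.3.** *We have $\mathcal G_v\subset\mathcal V_v$, with equality at every prime $\mathfrak p\subset\mathfrak m$ of height one.*

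*Proof.* Both $\mathcal G_{v,\mathfrak p}$ and $\mathcal V_{v,\mathfrak p}$ are lattices. They are equal if $v$ has no upper neighbour at $\mathfrak p$.

Suppose $u=vs_\beta$ is an upper neighbour, so that $m=\langle\nu_0,\beta^\vee\rangle$ is an integer. Put
$$m'=\langle\nu_0+\kappa,\beta^\vee\rangle=(n+1)m+\langle\zeta,\beta^\vee\rangle\ne0 .$$
By Proposition 3.4 and translation, $\mathcal V_{v,\mathfrak p}$ is $\mathcal M_{v,\mathfrak p}$ if $m'<0$, and is the smallest lattice if $m'>0$. To find $\mathcal G_{v,\mathfrak p}$, localize the filtration at the prime $I_v+\mathfrak pA$.

If $m\ne0$, only the component $v$ survives, and $\mathcal G_{v,\mathfrak p}=\mathcal N_{v,\mathfrak p}$. As $m$ and $m'$ have the same sign, the two lattices agree.

If $m=0$, the components $v$ and $u$ survive, and
$$\langle v\zeta-u\zeta,\rho^\vee\rangle=m'\,\langle v\beta,\rho^\vee\rangle .$$
So $v$ comes before $u$ exactly when $m'<0$. In that case $\mathcal G_{v,\mathfrak p}=\mathcal N_{v,\mathfrak p}=\mathcal M_{v,\mathfrak p}$. Otherwise $\mathcal G_{v,\mathfrak p}$ is the smallest lattice, by Proposition 3.4(iii). Again the two agree.

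Finally, tensor the exact sequence $0\to R_{\mathfrak m}\to\mathbb K\to\bigoplus_{\mathfrak p}\mathbb K/R_{\mathfrak p}$ with the flat module $\mathcal V_v$. This shows that $\mathcal V_v$ is the intersection of its localizations at primes of height one. The inclusion follows. $\square$

*Proof of Theorem 1.4.* It suffices to show that $\mathcal G_v=\mathcal V_v$ for all $v\in S$. Suppose not, and take $u$ minimal such that some $\mathcal V_v/\mathcal G_v$ is nonzero on $Y_u$. By Lemma 2.2,
$$(\mathcal V_v/\mathcal G_v)|_{Y_u}=\delta_u[q_v]\qquad(v\in S).$$
By Lemma 4.3, each $q_v$ vanishes at all primes of height one. Lemma 4.2 gives
$$\sigma_u(\mathcal G_v)=q_v[-1]\qquad(v\ne u).$$

If $u\notin S$, then $H^1\sigma_u(\mathcal P_{\mathfrak q})$ has a filtration with quotients $q_v$. They all vanish by (4.1), a contradiction.

Let $u\in S$. Then $\sigma_u(\mathcal G_u)=\mathfrak a_u$ in degree $0$, and $q_u=R_{\mathfrak m}/\mathfrak a_u$. Let $F'\subset F^u$ be the next step of the filtration. Both $\sigma_u(F')$ and $\sigma_u(\mathcal P_{\mathfrak q}/F^u)$ are concentrated in degree $1$, and $\sigma_u(F^u)$ lies in degrees $0$ and $1$.

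By (4.1) we get $\sigma_u(\mathcal P_{\mathfrak q}/F^u)=0$. So $q_v=0$ for $v$ before $u$, and $\sigma_u(F^u)\simeq R_{\mathfrak m}$. We obtain an exact sequence
$$0\to R_{\mathfrak m}\to\mathfrak a_u\to H^1\sigma_u(F')\to0,$$
whose last term is filtered by the $q_v$ with $v$ after $u$. The image of $R_{\mathfrak m}$ is a principal ideal contained in no prime of height one. It is therefore the unit ideal. So $\mathfrak a_u=R_{\mathfrak m}$ and all the $q_v$ vanish, again a contradiction. $\square$

## 5. Applications to $b$-functions and zeta functions

*Proof of Theorem 1.5.* By the Flatness theorem and translation, $\mathcal N_v^\mu$ is flat. So it is the intersection of its localizations at primes of height one, and the condition $b\,\mathcal N_v\subset\mathcal N_v^\mu$ on $Y_w$ may be tested at these primes.

By §3, the lattices $\mathcal N_{v,\mathfrak p}$ and $\mathcal N_{v,\mathfrak p}^\mu$ differ exactly when
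$$\mathfrak p=(\langle\nu,\beta^\vee\rangle-m),\qquad \beta\in E(v,w),\qquad m\in\mathbb Z,\qquad m\le0<m+\langle\mu,\beta^\vee\rangle .$$
In that case Lemma 3.2 shows that their quotient is killed by $\mathfrak p$, and that its support contains $Y^{vs_\beta}$. This cell meets $Y_w$. So the annihilator is the intersection of the listed primes, which is $(b_{v,w}^\mu)$. $\square$

We shall need a form of Nakayama's lemma. Let $M\in\mathcal C$, and let $\mathfrak m\subset R$ be a maximal ideal such that $M_{\mathfrak m}$ is nonzero and coherent over $\widetilde{\mathcal D}_{\mathfrak m}$. Then
$$(M/\mathfrak mM)|_{Y_w}\ne0. \tag{5.1}$$
Indeed, on a minimal chart $M_{\mathfrak m}$ equals $\delta_u[q]$, with $q$ nonzero and finitely generated. So $q/\mathfrak mq\ne0$, and $Y^u$ meets $Y_w$.

**Corollary 5.2.** *Let $\lambda_0\in\mathfrak h^*$. The section $\delta_v^{\lambda_0}$ generates the specialization of $\mathcal M_v|_{Y_w}$ at $\lambda_0$ if and only if*
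$$\langle\lambda_0+\rho,\beta^\vee\rangle\notin\mathbb Z_{>0}\quad\text{for all }\beta\in E(v,w).$$

*Proof.* By flatness and §3, this is the condition for $\mathcal N_{v,\mathfrak m}=\mathcal M_{v,\mathfrak m}$. It holds after translation by $-k\rho$ for large $k$, so $\mathcal M_{v,\mathfrak m}$ is coherent. Now apply (5.1) to $\mathcal M_v/\mathcal N_v$. $\square$

We say that a dominant $\mu$ has *full support* if $\langle\mu,\alpha_i^\vee\rangle>0$ whenever $s_i\le w$. Then $\langle\mu,\beta^\vee\rangle>0$ for all $\beta\in E(e,w)$.

**Corollary 5.3.** *If $\mu$ has full support, the roots of the Bernstein–Sato polynomial of $f^\mu$ on $X_w$ are exactly the numbers*
$$-\frac{\langle\rho,\beta^\vee\rangle+j}{\langle\mu,\beta^\vee\rangle},\qquad \beta\in E(e,w),\quad 0\le j<\langle\mu,\beta^\vee\rangle .$$

*Proof.* Substituting $\lambda=s\mu$ in the functional equation shows that this polynomial divides $b_{e,w}^\mu(s\mu)$.

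Conversely, work on $Y_w$. The module $\mathcal N_e\otimes_R\mathbb C[s]$ is torsion-free, by flatness. Over $\mathbb C(s)$ it coincides with $\mathcal M_e\otimes_R\mathbb C(s)$, since the line lies in none of the hyperplanes of Corollary 5.2. So it embeds in $\mathcal M_e\otimes_R\mathbb C[s]$, with image $\mathcal D[s]f^{s\mu}$. Hence
$$\mathcal D[s]f^{s\mu}/\mathcal D[s]f^{(s+1)\mu}=(\mathcal N_e/\mathcal N_e^\mu)\otimes_R\mathbb C[s].$$
By Theorem 1.5 and (5.1), this module has a nonzero fibre at each zero of $b_{e,w}^\mu(s\mu)$. $\square$

Finally, let $F$ be a finite extension of $\mathbb Q_p$. The $f_i$ have rational coefficients. Given a locally constant function $\Phi$ with compact support and unitary characters $\chi_i$ of $F^\times$, consider Igusa's zeta function
$$Z(\lambda)=\int_{X_w(F)}\Phi\,\prod_i\chi_i(f_i)\,|f_i|^{\lambda_i}\,dx .$$
It continues meromorphically, with poles of bounded order along hyperplanes with rational normal vectors [Ig], [Lo]. The strong monodromy conjecture predicts that the real parts of the poles lie in the zero locus of the Bernstein–Sato ideal. We locate the poles by the orbit argument used for prehomogeneous spaces in [KSZ].

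**Corollary 5.4.** *The real part of every polar hyperplane of $Z(\lambda)$ is $\{\langle\lambda+\rho,\beta^\vee\rangle=0\}$ for some $\beta\in E(e,w)$. Hence the strong monodromy conjecture holds for the tuple $(f_i)$, and for every $f^\mu$ with $\mu$ of full support.*

*Proof.* The integrand without $\Phi$ is the expression, in the chart $Y_w$, of a meromorphic family of generalized sections of line bundles on $Y(F)$. These sections are $N(F)$-invariant. They are eigenvectors for $T(F)$, with a character of absolute value $|t|^{\operatorname{Re}\lambda}$.

Take the leading Laurent coefficient along a polar hyperplane $H$, at a general point of $H$. It has the same equivariance, and it vanishes on $Y_e(F)$. Let $u\ne e$ be minimal such that it is nonzero on $Y_u(F)$. There it is supported on $Y^u(F)$ and invariant under $N_u(F)$.

A $p$-adic distribution has no transverse derivatives. So, in the trivialization given by $\Delta_u$, the coefficient is a multiple of the delta function of the normal coordinates. Its character therefore has absolute value $|t|^{\operatorname{Re}(u\nu)-\rho}$. Thus $u$ fixes $\operatorname{Re}\nu$.

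There are finitely many $u$, so one of them fixes $\operatorname{Re}\nu$ for all points of $H$. By Lemma 1.1, $u=s_\beta$, and $\operatorname{Re}H$ is as stated. The last assertion follows from Theorem 0.1 with $\mu=\rho$, and from Corollary 5.3 with $j=0$. $\square$
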